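\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lmm}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{df}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand\calA{{\cal A}}
\newcommand\calI{{\cal I}}
\newcommand\bfZ{{\bf Z}}
\newcommand\bfR{{\bf R}}
\newcommand\en{{\sf e}}
\newcommand\Tr{\mathop{\rm Tr}\nolimits}
\newcommand\tr{\mathop{\rm tr}\nolimits}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newenvironment{pf}{\par\noindent{\it Proof:}\ }{\ {\it End of Proof}\par\bigskip}

\begin{document}
\thispagestyle{empty}
\begin{center}
{\LARGE\bf On the Density of States and Energy Shells\\[3pt]
of Fixed Width in Quantum Spin Systems}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip\bigskip
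\noindent
We prove Boltzmann's law $\Omega(E+u)/\Omega(E)\to e^{\beta u}$ for the number
of eigenvalues in an energy shell of arbitrarily small fixed width, and we show
that the microcanonical states of such shells have only $\beta$-KMS limit points.
This holds for every translationally invariant finite range interaction whose
time evolution is not periodic, in any dimension, and at every prescribed energy
whose density is not extremal. No decay of correlation is assumed and phase
transitions are allowed. For a periodic time evolution there is a lattice version.
\par
We also show that, in KMS states, the central limit theorem for a local
observable implies the local limit theorem. The observable need not commute with
its translates or with the Hamiltonian.
\newpage

\section{Summary of Results}
The usual derivation of the Gibbs state begins with a heat bath of $N$ spins whose
energy lies in a shell $[E,E+\delta]$. One counts the eigenvalues $\Omega(E)$ in
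the shell and assumes that $\Omega(E+u)/\Omega(E)$ is close to $e^{\beta u}$ when
$u$ is of order one. This assumption is used in the theory of canonical typicality
\cite{GLTZ} and in the thermodynamics of small systems \cite{HO}. The
thermodynamic limit does not justify it, since that limit controls
$\log\Omega$ only up to $o(N)$, and only for wide shells. For an interacting quantum
system it is not even evident that a given shell of fixed width contains an
eigenvalue.
\par
For classical lattice systems, R.L.Dobrushin and B.Tirozzi \cite{DT} approached
the equivalence of ensembles by deriving the local limit theorem from the central
limit theorem (CLT). Their argument conditions on a part of the spins, and it is
not available for non-commuting interactions. The closest quantum results known
to us are the following.
\newline
(i) Equivalence of ensembles holds for shells of macroscopic width
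(R.Lima \cite{Lima}; M.P.M\"uller, E.Adlam, L.Masanes and N.Wiebe \cite{MAMW}).
\newline
(ii) Under exponential decay of correlation, F.G.S.L.Brand\~ao and M.Cramer
\cite{BC} reached the width $(\log N)^{2d}$ by means of a Berry--Esseen theorem.
The recent bound $N^{-1/2}{\rm polylog}(N)$ of \cite{CBGAS} likewise resolves
only shells whose width diverges.
\newline
(iii) H.Tasaki \cite{Tasaki}, and T.Kuwahara and K.Saito \cite{KS}, treated much
thinner shells, again under decay of correlation. There the position of the shell
is not prescribed. It is chosen so that its canonical weight is large.
\par
To our knowledge, the case of a fixed width at a prescribed energy has remained
open for general interactions, even for spin chains, and so has the local limit
theorem for general non-commuting observables. In this article we settle the
first problem, and we reduce the second to the CLT.
\par
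Our starting point is the work of T.Matsui \cite{Matsui} on the algebra of
fluctuation. Following E.Bolthausen \cite{Bolthausen}, he inserts a fluctuation
operator into the characteristic function and obtains an approximate closed
equation for it. The errors due to non-commutativity are summable commutators,
and he controls them in a class of quasi-local observables that the time evolution
preserves. The same class lets him pass the KMS condition to the limit. In his
argument the inserted operator is decoupled by mixing. We choose the inserted
operators so that the KMS condition decouples them instead. The resulting
equation needs no mixing, and it holds at frequencies of order one rather than
of order $N^{-1/2}$. The step is an analogue of integration by parts in Malliavin
calculus. For the density of states we use, in addition, a compactness argument
in the spirit of the classical ratio limit theorems \cite{Stone}.
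\bigskip
\par
We now fix the notation. Our reference for operator algebras is \cite{BR}.
Let $\calA$ be the $C^*$-tensor product of $q\times q$ matrix algebras over
$\bfZ^d$. We write $\calA_\Lambda$ for the subalgebra of $\Lambda\subset\bfZ^d$,
$\tau_x$ for the translations, and $\tr$ for the tracial state. The algebra
$\calA$ is simple. Distances are taken in the maximum norm, and $\Lambda(x,k)$ is
the cube of center $x$ and radius $k$.

\bigskip\noindent{\bf Time Evolution and its Span}\newline
Let $\calI(r,J)$ be the set of interactions $\Phi(X)=\Phi(X)^*\in\calA_X$ such
that $\norm{\Phi(X)}\le J$, and $\Phi(X)=0$ when the diameter of $X$ exceeds $r$.
Set $H_\Lambda=\sum_{X\subset\Lambda}\Phi(X)$, and let $\alpha_t$ be the time
evolution of the infinite system. For real $\beta$, a state $\omega$ is
$\beta$-KMS if
\begin{equation}
\omega(XZ)=\omega(Z\alpha_{i\beta}(X))
\label{kms}
\end{equation}
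for all entire analytic $X$ and all $Z$. For $\beta=0$ this means $\omega=\tr$.
A finite volume Gibbs state, extended by the trace, is a KMS state of the
truncated interaction.

\begin{df}
A translationally invariant interaction is non-trivial if $\alpha_t\ne{\rm id}$
for some $t$. Its period $T$ is then the least $t>0$ with $\alpha_t={\rm id}$,
and $T=\infty$ if there is no such $t$. Its span is $\kappa=2\pi/T$. The
interaction is aperiodic if $\kappa=0$.
\end{df}
A single time dependent correlation function that is not periodic suffices for
$\kappa=0$. Examples are given in Section 5.

\bigskip\noindent{\bf Local Limit Theorem}\newline
The observables are described by a second interaction $\Psi\in\calI(r,J)$, which
is translationally invariant. A {\em $\Psi$-sum over $\Lambda$} is an operator
$S=\sum_{X\in{\cal F}}\Psi(X)$, where ${\cal F}$ is a finite family of sets
containing all subsets of $\Lambda$. Local Hamiltonians are of this form, and so
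is $\sum_{x\in\Lambda}\tau_x(Q)$ for local selfadjoint $Q$.

\begin{theorem}\label{thm:char}
Let $\Psi$ be non-trivial with period $T$, let $0<T_0<T$, and let $\beta\in\bfR$.
There is a constant $C$ with the following property. For every
$\Phi\in\calI(r,J)$, every $\beta$-KMS state $\omega$ of $\Phi$, every cube
$\Lambda$ and every $\Psi$-sum $S$ over $\Lambda$,
\begin{equation}
\abs{\omega(e^{itS})}\le\frac{C}{1+\abs{\Lambda}t^2}\qquad(\abs t\le T_0),
\label{char}
\end{equation}
and $\omega(1_{[E,E+1]}(S))\le C\abs\Lambda^{-1/2}$ for all real $E$.
\end{theorem}
Neither $\Phi$ nor $\omega$ has to be translationally invariant. From now on
$\Lambda_n=[-n,n]^d$ and $N=\abs{\Lambda_n}$.

\begin{theorem}\label{thm:llt}
Let $\Psi$ be non-trivial with span $\kappa$, let $S_n$ be $\Psi$-sums over
$\Lambda_n$, and let $\omega_n$ be $\beta$-KMS states of interactions in
$\calI(r,J)$. Suppose that, for some constants $a_n$, the law of
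$(S_n-a_n)/\sqrt N$ in $\omega_n$ converges weakly. Then the limit has a bounded
continuous density $\varrho$.
\newline
(i) If $\kappa=0$, then for every bounded interval $I$
\begin{equation}
\lim_{n\to\infty}\ \sup_{E\in\bfR}
\abs{\sqrt N\,\omega_n(1_{E+I}(S_n))-\abs I\,
\varrho\Bigl(\frac{E-a_n}{\sqrt N}\Bigr)}=0 .
\label{llt}
\end{equation}
(ii) If $\kappa>0$ and the spectrum of $S_n$ lies in $b_n+\kappa\bfZ$, then
(\ref{llt}) holds with $E+I$ replaced by $\{E\}$, with $\abs I$ replaced by
$\kappa$, and with the supremum taken over $b_n+\kappa\bfZ$.
\end{theorem}
Let $\varphi_\beta$ be the Gibbs state of a translationally invariant finite range
interaction on $\bfZ$, and let $Q$ be local and selfadjoint. By Theorems 1.3 and
1.5 of \cite{Matsui}, the law of
$N^{-1/2}\sum_{\abs x\le n}(\tau_x(Q)-\varphi_\beta(Q))$ converges to the centered
Gaussian of variance
$\sigma^2=\sum_x\{\varphi_\beta(Q\tau_x(Q))-\varphi_\beta(Q)^2\}$.
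Hence Theorem \ref{thm:llt} gives an unconditional statement for chains.

\begin{cor}
In this situation, suppose that the translates of $Q$ form a non-trivial
interaction. Then $\sigma^2>0$, and the conclusions of Theorem \ref{thm:llt} hold
for $S_n=\sum_{\abs x\le n}\tau_x(Q)$ with the Gaussian density of variance
$\sigma^2$.
\end{cor}

\bigskip\noindent{\bf Density of States and Microcanonical States}\newline
Let $\Phi\in\calI(r,J)$ be translationally invariant and non-trivial, with span
$\kappa$. We consider
$$H_n=H_{\Lambda_n}+V_n,\qquad
V_n=V_n^*\in\calA_{\Lambda_n\setminus\Lambda_{n-r}},\qquad\norm{V_n}=o(N).$$
This includes free and periodic boundary conditions. Let $\Omega_n(I)$ be the
number of eigenvalues of $H_n$ in $I$, counted with multiplicity. We put
$\Tr=q^N\tr$, which is the usual trace on $\calA_{\Lambda_n}$. The microcanonical
state of the shell $E_n+I$ is
$$\rho_n(A)=\frac{\Tr(1_{E_n+I}(H_n)A)}{\Omega_n(E_n+I)}\qquad(A\in\calA),$$
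and its space average is $N^{-1}\sum_{x\in\Lambda_n}\rho_n\circ\tau_x$.
\par
The energy densities of translationally invariant states fill an interval
$[\en_-,\en_+]$. Let $s(\en)$ be the largest mean entropy of such a state with
energy density $\en$. The function $s$ is concave, and it is differentiable on
$(\en_-,\en_+)$ (see Section 2). The following is our main result.

\begin{theorem}\label{thm:main}
Let $\en\in(\en_-,\en_+)$ and $\beta=s'(\en)$. Let $E_n$ be any sequence with
$E_n/N\to\en$, and let $I$ be any bounded interval with $\abs I>\kappa$.
\newline
(i) We have $\log\Omega_n(E_n+I)=Ns(\en)+o(N)$. Every weak$^*$ limit point of the
space averages of $\rho_n$ is a translationally invariant $\beta$-KMS state with
energy density $\en$.
\newline
(ii) If $\kappa=0$, then for every bounded interval $I'$
\begin{equation}
\lim_{n\to\infty}\frac{\Omega_n(E_n+I')}{\Omega_n(E_n+I)}
=\frac{\int_{I'}e^{\beta y}dy}{\int_Ie^{\beta y}dy}.
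\label{ratio}
\end{equation}
Moreover, every weak$^*$ limit point of $\rho_n$ itself is a $\beta$-KMS state.
In particular, if the $\beta$-KMS state is unique, $\rho_n$ converges to it.
\newline
(iii) Let $\kappa>0$. Let $F\ge0$ be continuous with compact support, and positive
on an interval of length greater than $\kappa$. Then for $u\in\kappa\bfZ$
$$\lim_{n\to\infty}\frac{\Tr F(H_n-E_n-u)}{\Tr F(H_n-E_n)}=e^{\beta u},$$
and every weak$^*$ limit point of the states with density proportional to
$F(H_n-E_n)$ is $\beta$-KMS.
\end{theorem}
The energy density $\en$ may lie in a region of phase coexistence. The derivation
mentioned at the beginning is now rigorous for every aperiodic bath.

\begin{cor}
Let $\kappa=0$ and let $h$ be a selfadjoint matrix. In the microcanonical state of
$h\otimes1+1\otimes H_n$ for the shell $E_n+I$, the density matrix of the first
factor converges to $e^{-\beta h}/\Tr e^{-\beta h}$.
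\end{cor}
Indeed, an eigenvector of $h$ with eigenvalue $h_i$ has weight proportional to
$\Omega_n(E_n-h_i+I)$, and (\ref{ratio}) applies.
\bigskip
\par
Section 2 collects preliminary facts. Theorems \ref{thm:char} and \ref{thm:llt}
are proved in Section 3, and Theorem \ref{thm:main} in Section 4. Section 5
contains examples, a discussion of sharpness, and the questions that remain.

\section{Localization and Equilibrium States}
We use the Lieb--Robinson bound \cite{LR,NOS} in the following form. There are
constants $C,v_0$, depending only on $d,r,J$, such that for $\Phi\in\calI(r,J)$,
$A\in\calA_{\Lambda(x,k)}$, $l\ge0$ and $\Delta=\Lambda(x,k+l)$,
\begin{equation}
\norm{\alpha_t(A)-e^{itH_\Delta}Ae^{-itH_\Delta}}
\le C\norm A(1+k+l)^de^{v_0\abs t-l}.
\label{lr}
\end{equation}
By Duhamel's formula, only the terms $\Phi(X)$ with $X$ meeting $\Delta$ enter
this estimate. It therefore also holds for the evolution generated by any
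Hamiltonian that consists of these terms and of an operator localized outside
$\Delta$.
\par
Let $d_{x,k}(A)$ be the distance from $A$ to $\calA_{\Lambda(x,k)}$. For
$\lambda\ge0$ set
$$\norm A_{x,\lambda}=\norm A+\sup_{k\ge0}(1+k)^\lambda d_{x,k}(A).$$
These norms are a polynomial variant of those of \cite{Matsui}.

\begin{lmm}\label{lem:loc}
Let $\Phi\in\calI(r,J)$ and $\delta(A)=i\sum_X[\Phi(X),A]$. The following hold
with constants $C$ depending only on $d,r,J,\lambda$.
\newline
(i) $\norm{AB}_{x,\lambda}\le C\norm A_{x,\lambda}\norm B_{x,\lambda}$. If
$A\ge c>0$, then $\norm{A^{-1}}_{x,\lambda}\le c^{-1}+2c^{-2}\norm A_{x,\lambda}$.
\newline
(ii) $\norm{[A,B]}\le C\norm A_{x,\lambda}\norm B_{y,\lambda}(1+\abs{x-y})^{-\lambda}$.
\newline
(iii) $\norm{\alpha_t(A)}_{x,\lambda}\le Ce^{v_0\abs t}\norm A_{x,\lambda}$.
\newline
(iv) $\norm{\delta(A)}_{x,\lambda}\le C\norm A_{x,\lambda+d+2}$.
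\end{lmm}
\begin{pf}
Let $A_k$ be the image of $A$ under the trace preserving conditional expectation
onto $\calA_{\Lambda(x,k)}$. Then $\norm{A_k}\le\norm A$ and
$\norm{A-A_k}\le2d_{x,k}(A)$, and $A\ge c$ implies $A_k\ge c$. For (i), compare
$AB$ with $A_kB_k$, and $A^{-1}$ with $A_k^{-1}$. For (ii), approximate $A$ and $B$
on disjoint cubes around $x$ and $y$. For (iii), apply (\ref{lr}) to
$A_{\lfloor k/2\rfloor}$. This gives
$$d_{x,k}(\alpha_t(A))\le2d_{x,\lfloor k/2\rfloor}(A)
+C\norm A(1+k)^de^{v_0\abs t-k/2}.$$
For (iv), write $A=\sum_{k\ge0}(A_k-A_{k-1})$ with $A_{-1}=0$. The element
$\delta(A_k-A_{k-1})$ lies in $\calA_{\Lambda(x,k+r)}$, and its norm is at most
$C(1+k)^{-\lambda-2}\norm A_{x,\lambda+d+2}$. Summation over $k$ gives the claim.
\end{pf}

For integrable $f$ we write
$$\alpha_f(A)=\int f(t)\alpha_t(A)\,dt,\qquad\hat f(v)=\int f(t)e^{itv}\,dt .$$
Let $g_\epsilon$ be the centered Gaussian density of variance $\epsilon^2\le1$, and
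put $A^\epsilon=\alpha_{g_\epsilon}(A)$. This element is entire analytic, with
$\alpha_z(A^\epsilon)=\int g_\epsilon(t-z)\alpha_t(A)dt$. By Lemma
\ref{lem:loc} (iii),
\begin{equation}
\norm{A^\epsilon}_{x,\lambda}\le C\norm A_{x,\lambda},\qquad
\norm{\alpha_{i\beta}(A^\epsilon)}_{x,\lambda}
\le Ce^{\beta^2/2\epsilon^2}\norm A_{x,\lambda}.
\label{smear}
\end{equation}
For local $A$ we also have $\norm{A^\epsilon-A}\le\epsilon\norm{\delta(A)}$.
\bigskip
\par
In the rest of this section $\Phi$ and $H_n$ are as in Theorem \ref{thm:main}. For a
translationally invariant state $\nu$, let $\en(\nu)$ be its energy density and
$s(\nu)$ its mean entropy. We use these facts from Section 6.2.4 of \cite{BR}.
The mean entropy is affine and upper semicontinuous, and it is the infimum over
cubes $\Delta$ of $S(\nu|_\Delta)/\abs\Delta$. The variational principle reads
\begin{equation}
p(\beta):=\lim_nN^{-1}\log\Tr e^{-\beta H_n}=\max_\nu\{s(\nu)-\beta\en(\nu)\}.
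\label{var}
\end{equation}
The maximizers, called equilibrium states, are $\beta$-KMS. Since the functional in
(\ref{var}) is affine, they form a face of the translationally invariant states.
\par
Let $\beta$ be the slope of a supporting line of $s$ at $\en\in(\en_-,\en_+)$. Then
$p(\beta)=s(\en)-\beta\en$, and a state with $\en(\nu)=\en$ and $s(\nu)=s(\en)$ is an
equilibrium state. A state that is KMS for two values of $\beta$ forces $\alpha_t$
to be trivial, by uniqueness of the modular group and simplicity of $\calA$. So the
slope is unique and $s$ is differentiable at $\en$. The next lemma is standard.

\begin{lmm}\label{lem:thermo}
Let $\en\in(\en_-,\en_+)$ and $\beta=s'(\en)$.
\newline
(i) Let $\sigma_n$ be states of $\calA_{\Lambda_n}$, extended by the trace, with
$\sigma_n(H_n)/N\to\en$ and entropy $S(\sigma_n)\ge Ns(\en)-o(N)$. Then every limit
point of their space averages is an equilibrium state for $\beta$ with energy
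density $\en$.
\newline
(ii) There are numbers $E_n'=N\en+o(N)$ such that
$\log\Omega_n(E_n'+[0,1])\ge Ns(\en)-o(N)$.
\end{lmm}
\begin{pf}
(i) A limit point $\nu$ is translationally invariant and $\en(\nu)=\en$. Let
$\bar\sigma_n$ be the space average and let $\Delta$ be a cube. Apply subadditivity
to each of the $\abs\Delta$ tilings of $\bfZ^d$ by translates of $\Delta$, and then
use concavity. We get $S(\sigma_n)/N\le S(\bar\sigma_n|_\Delta)/\abs\Delta+o(1)$.
Hence $s(\nu)\ge s(\en)$.
\par
(ii) Choose $\nu$ with $\en(\nu)=\en$ and $s(\nu)=s(\en)$. Tile $\Lambda_n$ by cubes
of side $\ell$. Let $\sigma_n$ be the product of the restrictions of $\nu$ to the
complete cubes and of the trace on the remaining sites. The operator $H_n$ differs
from the sum of the Hamiltonians of these cubes by $O(N/\ell)+o(N)$ in norm. By
Chebyshev's inequality there is $C$, independent of $\ell$, such that the spectral
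projection $\Pi$ of $H_n$ for $\abs{H_n-N\en}\le CN/\ell$ satisfies
$\sigma_n(\Pi)\ge3/4$ for large $n$. By the law of large numbers, the eigenvalues of
the density matrix of $\sigma_n$ that exceed $e^{-Ns(\en)+N/\ell}$ have total weight
$o(1)$. Thus $\Tr\Pi\ge\frac12e^{Ns(\en)-N/\ell}$ for large $n$. Divide the energy
range of $\Pi$ into $O(N)$ unit intervals, take the most populated one, and let
$\ell$ tend to infinity slowly.
\end{pf}

\section{Proof of Theorems \ref{thm:char} and \ref{thm:llt}}
Let $\gamma_t$ be the time evolution of $\Psi$ and let $\delta_\Psi$ be its
generator. For local $A$ set
$$D_t(A)=\int_0^1\gamma_{yt}(\delta_\Psi(A))\,dy .$$
This is norm continuous in $t$. It equals $t^{-1}(\gamma_t(A)-A)$ for $t\ne0$, and
$\delta_\Psi(A)$ for $t=0$.
\par
We outline the argument first. We shall write the unit as $\sum_jD_t(X_j)Y_j$ near
each site. The KMS condition then turns $t\,\omega(e^{-itS})$ into an expectation
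with an inserted operator $K_t$, the space average of
$\sum_j(X_jY_j-Y_j\alpha_{i\beta}(X_j))$. The same condition shows that
$\abs\Lambda^{1/2}K_t$ has bounded second moment. Two insertions give (\ref{char}).

\begin{lmm}\label{lem:ideal}
There are local elements $A_1,\dots,A_m$ and $c>0$ such that
$$\sum_{j=1}^mD_t(A_j)D_t(A_j)^*\ge4c^2\qquad(\abs t\le T_0).$$
\end{lmm}
\begin{pf}
Fix $t$. Let ${\cal J}$ be the closed linear span of the elements $D_t(A)Y$, with $A$
local and $Y\in\calA$. It is a right ideal. For local $U$,
$$UD_t(A)Y=D_t(UA)Y-D_t(U)\gamma_t(A)Y\in{\cal J},$$
so ${\cal J}$ is a two-sided ideal. It is not zero, because $\gamma_t\ne{\rm id}$ for
$0<\abs t\le T_0$, and $\delta_\Psi$ does not vanish on the local elements. Hence
${\cal J}=\calA$, and some finite sum $\sum_jD_t(A_j)Y_j$ is invertible. The row
$(D_t(A_j))_j$ then has a right inverse, so $\sum_jD_t(A_j)D_t(A_j)^*$ is strictly
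positive. This persists in a neighborhood of $t$. Cover $[-T_0,T_0]$ by finitely many
such neighborhoods and take the union of the corresponding families.
\end{pf}

Now let $\Phi,\omega,\Lambda,S$ be as in Theorem \ref{thm:char}, let $\alpha_t$ be the
evolution of $\Phi$, and let $0<\abs t\le T_0$. The constants below do not depend on
$\Phi,\omega,\Lambda,S,t$. For any $A\in\calA$ set
\begin{equation}
D^S_t(A)=t^{-1}(e^{itS}Ae^{-itS}-A)=\int_0^1e^{iytS}\,i[S,A]\,e^{-iytS}dy .
\label{DS}
\end{equation}
Since $S$ is the Hamiltonian of an interaction in $\calI(r,J)$, Lemma \ref{lem:loc}
applies to its evolution.

\begin{lmm}\label{lem:unit}
There is a constant $\ell$ with the following property. Let $\Lambda^\circ$ be the set
of $x$ with $\Lambda(x,\ell)\subset\Lambda$. For $x\in\Lambda^\circ$ and $1\le j\le m$
there are $\alpha$-entire elements $X_{j,x}$, independent of $t$, and elements
$Y_{j,x}=Y_{j,x}(t)$, such that
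\begin{equation}
\sum_jD^S_t(X_{j,x})Y_{j,x}=1 .
\label{unit}
\end{equation}
The norms $\norm\cdot_{x,d+1}$ of $X_{j,x}$, $\alpha_{i\beta}(X_{j,x})$ and $Y_{j,x}$ are
bounded by a constant.
\end{lmm}
\begin{pf}
For large $\ell$ and $x\in\Lambda^\circ$ we have
$i[S,\tau_x(A_j)]=\tau_x(\delta_\Psi(A_j))$. Applying (\ref{lr}) to both evolutions,
we obtain
$$\norm{D^S_t(\tau_x(A_j))-\tau_x(D_t(A_j))}\le C\ell^de^{-\ell}.$$
Put $X_{j,x}=(\tau_x(A_j))^\epsilon$, where the smoothing is taken with respect to
$\alpha$. By (\ref{DS}), (\ref{smear}) and Lemma \ref{lem:loc} (ii),
\begin{align*}
\norm{D^S_t(X_{j,x}-\tau_x(A_j))}&\le\norm{[S,X_{j,x}-\tau_x(A_j)]}\\
&\le C\sum_{y\in\bfZ^d}\min\{\epsilon,(1+\abs y)^{-d-1}\}.
\end{align*}
The last sum tends to zero with $\epsilon$. Fix $\ell$ and $\epsilon$ so that the rows
$(D_t^S(X_{j,x}))_j$ and $(\tau_x(D_t(A_j)))_j$ differ by at most $c$ in norm. By Lemma
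\ref{lem:ideal},
$$M_x:=\sum_jD^S_t(X_{j,x})D^S_t(X_{j,x})^*\ge c^2 .$$
Then $Y_{j,x}=D^S_t(X_{j,x})^*M_x^{-1}$ satisfies (\ref{unit}). The bounds on $X_{j,x}$
and $\alpha_{i\beta}(X_{j,x})$ are (\ref{smear}), and they hold for every $\lambda$. By
(\ref{DS}) and Lemma \ref{lem:loc} (iii), (iv), the norm
$\norm{D_t^S(X_{j,x})}_{x,d+1}$ is bounded. Lemma \ref{lem:loc} (i) gives the bound on
$Y_{j,x}$.
\end{pf}

\noindent{\it Proof of Theorem \ref{thm:char}.}
We may suppose that the side of $\Lambda$ is at least $4\ell$, since otherwise
(\ref{char}) holds with a large constant. Then
$\abs{\Lambda^\circ}\ge2^{-d}\abs\Lambda$. Define
$$K_t=\frac1{\abs{\Lambda^\circ}}\sum_{x\in\Lambda^\circ}\sum_j
\bigl(X_{j,x}Y_{j,x}(t)-Y_{j,x}(t)\,\alpha_{i\beta}(X_{j,x})\bigr).$$
By (\ref{kms}), $\omega(ZY\alpha_{i\beta}(X))=\omega(XZY)$. Therefore, for every
$Z\in\calA$,
\begin{equation}
\omega(ZK_t)=\frac1{\abs{\Lambda^\circ}}\sum_{x,j}\omega([Z,X_{j,x}]\,Y_{j,x}(t)).
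\label{ibp}
\end{equation}
Lemma \ref{lem:loc} (i), (ii) with $\lambda=d+1$ gives
\begin{equation}
\norm{[K_{\pm t}^*,X_{j,x}]}\le C\abs\Lambda^{-1}.
\label{comm}
\end{equation}
Taking $Z=K_t^*$ in (\ref{ibp}), and doing the same for $-t$, we find
\begin{equation}
\omega(K_{\pm t}^*K_{\pm t})\le C\abs\Lambda^{-1}.
\label{second}
\end{equation}
Let $W=e^{-itS}$. Then $[W,X]=-tWD_t^S(X)$. Replace $Z$ by $ZW$ in (\ref{ibp}) and use
(\ref{unit}). This yields
\begin{equation}
\omega(ZWK_t)=-t\,\omega(ZW)
+\frac1{\abs{\Lambda^\circ}}\sum_{x,j}\omega([Z,X_{j,x}]\,WY_{j,x}(t)).
\label{stein}
\end{equation}
With $Z=1$ and $-t$ in place of $t$, this reads $\omega(W^*K_{-t})=t\,\omega(W^*)$.
Its complex conjugate is $\omega(K_{-t}^*W)=t\,\omega(W)$. Now take $Z=K_{-t}^*$ in
(\ref{stein}). By (\ref{comm}),
$$\abs{t^2\omega(W)+\omega(K_{-t}^*WK_t)}\le C\abs\Lambda^{-1}.$$
By the Schwarz inequality and (\ref{second}),
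$\abs{\omega(K_{-t}^*WK_t)}\le C\abs\Lambda^{-1}$. Together with
$\abs{\omega(W)}\le1$, this proves (\ref{char}).
\par
For the last assertion we recall Selberg's functions \cite{Vaaler}. For a bounded
interval $I$ there are continuous integrable functions $F_-\le1_I\le F_+$ with
$\int F_\pm=\abs I\pm2\pi/T_0$, whose Fourier transforms vanish outside $[-T_0,T_0]$.
For $I=[0,1]$, Fourier inversion gives
$$\omega(F_+(S-E))\le C\int_{-T_0}^{T_0}\abs{\omega(e^{itS})}\,dt\le C\abs\Lambda^{-1/2}.$$
{\it End of Proof}
\bigskip

\noindent{\it Proof of Theorem \ref{thm:llt}.}
Put $\phi_n(y)=\omega_n(e^{iy(S_n-a_n)/\sqrt N})$, and let $\phi$ be its pointwise
limit. By (\ref{char}), $\abs{\phi_n(y)}\le C/(1+y^2)$ for $\abs y\le T_0\sqrt N$. So
$\phi$ is integrable and $\varrho$ is bounded and continuous. For $F=F_\pm$,
$$\sqrt N\,\omega_n(F(S_n-E))=\frac1{2\pi}\int\hat F(-y/\sqrt N)\,\phi_n(y)\,
e^{-iy(E-a_n)/\sqrt N}dy .$$
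By dominated convergence, $\hat F(-y/\sqrt N)\phi_n(y)$ tends to $\hat F(0)\phi(y)$ in
$L^1$. The right-hand side is thus $\varrho((E-a_n)/\sqrt N)\int F+o(1)$, uniformly in
$E$. If $\kappa=0$, then $T_0$ is arbitrary and (i) follows. For (ii), apply the same
argument with $T_0=T/2$ to the formula
$$\omega_n(1_{\{E\}}(S_n))=\frac\kappa{2\pi}\int_{-T/2}^{T/2}\omega_n(e^{it(S_n-E)})\,dt
\qquad(E\in b_n+\kappa\bfZ).$$
{\it End of Proof}

\section{Proof of Theorem \ref{thm:main}}
At phase coexistence, the canonical probability of the shell can be much smaller than
the errors in Section 3. We therefore normalize near the shell and pass to a limit.
The inserted operators now carry a definite amount of energy, and they are averaged
over the whole volume.
\par
In the GNS representation of $\tr$, write the unitary group implementing $\alpha_t$ as
$e^{itL}$, and let $\Sigma$ be the spectrum of $L$. As the trace is faithful, the map
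$\alpha_f$ is non-zero exactly when $\hat f$ does not vanish identically on $\Sigma$.
Since $\alpha_f(A)^*=\alpha_{\bar f}(A^*)$, we have $\Sigma=-\Sigma$. Also,
$\alpha_t={\rm id}$ exactly when $e^{itu}=1$ for all $u\in\Sigma$. The closed subgroup
$\Gamma$ generated by $\Sigma$ is therefore $\bfR$ if $\kappa=0$, and $\kappa\bfZ$ if
$\kappa>0$.
\par
The elements $X=\alpha_f(A)$ with $\hat f\in C_c^\infty$ form a dense $*$-subalgebra
$\calA_c$ of entire elements, invariant under $\alpha_z$. For such $X$ put
$X'=\alpha_{-i\beta/2}(X)$. This amounts to multiplying $\hat f(v)$ by $e^{\beta v/2}$.
By polarization, an $\alpha$-invariant positive functional $\psi$ satisfies the
$\beta$-KMS condition if and only if
\begin{equation}
\psi(X^*X)=\psi(X'X'^*)\qquad(X\in\calA_c).
\label{kms2}
\end{equation}

\begin{lmm}\label{lem:compare}
Let $\psi_1,\psi_2$ be positive $\beta$-KMS functionals and let $\alpha_f\ne0$. If
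$\psi_1(X^*X)\le\psi_2(X^*X)$ for all $X\in\alpha_f(\calA)$, then $\psi_1\le\psi_2$.
\end{lmm}
\begin{pf}
We may suppose that $\psi=\psi_1+\psi_2\ne0$. Let $(\pi,\xi_0)$ be its GNS
representation, and let $e^{itL_\psi}$ implement $\alpha_t$ and fix $\xi_0$. The vector
$\xi_0$ is separating for $\pi(\calA)''$, and
$$(\psi_2-\psi_1)(A)=\langle\xi_0,z\pi(A)\xi_0\rangle$$
for a selfadjoint $z$ in the center of $\pi(\calA)''$ (Corollary 5.3.9 and Proposition
5.3.29 of \cite{BR}). Both functionals are invariant, so $z$ commutes with
$e^{itL_\psi}$.
\par
The hypothesis says that $\langle\xi,z\xi\rangle\ge0$ for
$\xi=\hat f(L_\psi)\pi(A)\xi_0$. By density, this holds on the whole range of
$\hat f(L_\psi)$. Let $P$ be the spectral projection of $z$ for $(-\infty,0)$, and
choose $A$ with $\alpha_f(A)\ne0$. The vector
$$\xi=\hat f(L_\psi)P\pi(A)\xi_0=P\pi(\alpha_f(A))\xi_0$$
lies in that range and in the range of $P$. So $\xi=0$, and hence
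$P\pi(\alpha_f(A))=0$. The homomorphism $P\pi(\cdot)$ of the simple algebra $\calA$ has
a non-zero kernel, so $P=0$.
\end{pf}

We abbreviate $p=p(\beta)=s(\en)-\beta\en$. For $F\in C_c(\bfR)$ we put
$R_n(F)=F(H_n-E_n)e^{-\beta H_n}$.

\begin{pro}\label{pro:limit}
Suppose that $E_n/N\to\en$, and that the numbers $c_n>0$ satisfy
\begin{equation}
\log c_n\ge Np-o(N),\qquad\sup_nc_n^{-1}\Tr R_n(F)<\infty\quad(0\le F\in C_c(\bfR)).
\label{hyp}
\end{equation}
Then every subsequence has a further subsequence along which
$$\nu_F(B)=\lim c_n^{-1}\Tr(R_n(F)B)$$
exists for all $F\in C_c(\bfR)$ and $B\in\calA$. The Radon measure $\mu(F)=\nu_F(1)$ is
invariant under translation by $\Gamma$. For $F\ge0$, the functional $\nu_F$ satisfies
the $\beta$-KMS condition.
\end{pro}
\begin{pf}
By separability and (\ref{hyp}), we can choose the subsequence so that
$$m(F;B,A)=\lim\frac1{c_nN}\sum_{x\in\Lambda_n}\Tr\bigl(R_n(F)B\tau_x(A)\bigr)$$
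exists for all $F,B,A$. Then $\nu_F(B)=m(F;B,1)$.
\par
Let $\alpha^n_t$ be the evolution generated by $H_n$. By (\ref{lr}) and dominated
convergence, $\alpha^n_t(B)\to\alpha_t(B)$, and for integrable $f$
\begin{equation}
\alpha^n_f(B)\to\alpha_f(B),\qquad
\frac1N\sum_{x\in\Lambda_n}\norm{\alpha^n_f(\tau_x(A))-\tau_x(\alpha_f(A))}\to0 .
\label{bulk}
\end{equation}
In particular $\nu_F$ is $\alpha$-invariant. We also have
\begin{equation}
\frac1N\sum_{x\in\Lambda_n}\norm{[B,\tau_x(A)]}\to0 .
\label{abel}
\end{equation}

\medskip\noindent
{\it Step 1. For $F\ge0$ and $B\ge0$, the functional $m(F;B,\cdot)$ is positive and
$\beta$-KMS.}
If $\mu(F)=0$, it vanishes. Otherwise the density matrix $R_n(F)/\Tr R_n(F)$ has norm at
most $Ce^{-\beta E_n}/c_n$. Its entropy is thus at least $Ns(\en)-o(N)$, and its energy is
$E_n+O(1)$. By Lemma \ref{lem:thermo} (i), $m(F;1,\cdot)$ is a multiple of an equilibrium
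state. By (\ref{abel}), both terms on the right of
$$\norm B\,m(F;1,\cdot)=m(F;B,\cdot)+m(F;\norm B-B,\cdot)$$
are positive, and they are translationally invariant. The claim follows because the
equilibrium states form a face.

\medskip\noindent
{\it Step 2. Transfer of energy.}
For $F\ge0$ and $\eta>0$, set $F^\eta(y)=\max_{\abs v\le\eta}F(y+v)$. Let $u\in\Sigma$ and
$w\in\bfR$, and put $G=F^{2\eta}(\cdot-u-w)$. Let $Y=\alpha_g(B)$, where
$\hat g\in C_c^\infty$ is supported in $[w-\eta,w+\eta]$. We claim that
\begin{equation}
\nu_F(Y^*Y)\le\nu_G(Y'Y'^*).
\label{transfer}
\end{equation}
Choose $\hat f\in C_c^\infty$ supported in $[u-\eta,u+\eta]$ with $\hat f(u)\ne0$. For
$A\in\calA$ put
$$X=\alpha_f(A),\qquad Z=\alpha^n_g(B)\,\alpha^n_f(\tau_x(A)),\qquad
Z'=e^{\beta H_n/2}Ze^{-\beta H_n/2}.$$
Let $H_n=\sum_ih_i\Pi_i$ be the spectral decomposition. Then $\Pi_jZ\Pi_i=0$ unless
$\abs{h_j-h_i-u-w}\le2\eta$. In the latter case $F(h_i-E_n)\le G(h_j-E_n)$. Since
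$\Tr(\Pi_iZ^*\Pi_jZ)=\Tr(\Pi_jZ\Pi_iZ^*)\ge0$, we obtain
\begin{align*}
\Tr(R_n(F)Z^*Z)&=\sum_{i,j}F(h_i-E_n)e^{-\beta h_i}\Tr(\Pi_iZ^*\Pi_jZ)\\
&\le\sum_{i,j}G(h_j-E_n)e^{-\beta h_j}e^{\beta(h_j-h_i)}\Tr(\Pi_jZ\Pi_iZ^*)\\
&=\Tr(R_n(G)Z'Z'^*).
\end{align*}
The operator $Z'$ arises from $Z$ by multiplying $\hat f(v)$ and $\hat g(v)$ by
$e^{\beta v/2}$. Divide by $c_n$, average over $x\in\Lambda_n$, and use (\ref{hyp}),
(\ref{bulk}) and (\ref{abel}). This gives
$$m(F;Y^*Y,X^*X)\le m(G;Y'Y'^*,X'X'^*)=m(G;Y'Y'^*,X^*X).$$
The equality is due to Step 1 and (\ref{kms2}). As $A$ is arbitrary, Lemma
\ref{lem:compare} shows that $m(F;Y^*Y,\cdot)\le m(G;Y'Y'^*,\cdot)$. Evaluation at the
unit proves (\ref{transfer}).

\medskip\noindent
{\it Step 3. Invariance of $\mu$.}
Take $w=0$, $B=1$ and $\hat g(0)=1$, so that $Y=Y'=1$. As $\eta\to0$, the functions
$F^{2\eta}$ converge to $F$ uniformly, with supports in a fixed compact set. Thus
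(\ref{transfer}) gives $\mu(F)\le\mu(F(\cdot-u))$ for $u\in\Sigma$. Since
$\Sigma=-\Sigma$, equality holds. The translations that preserve $\mu$ form a closed
group, which therefore contains $\Gamma$.

\medskip\noindent
{\it Step 4. The KMS condition for $\nu_F$.}
If $Y\ne0$ in Step 2, then $\Sigma$ meets $[w-\eta,w+\eta]$. We can then choose
$u\in\Sigma$ with $\abs{u+w}\le\eta$, and (\ref{transfer}) gives
\begin{equation}
\nu_F(Y^*Y)\le\nu_{F^{3\eta}}(Y'Y'^*).
\label{narrow}
\end{equation}
This is trivially true for $Y=0$ as well. Choose real $\hat g_k\in C_c^\infty$ supported
in $[(k-1)\eta,(k+1)\eta]$ with $\sum_{k\in\bfZ}\hat g_k^2=1$. For $B\in\calA_c$ put
$Y_k=\alpha_{g_k}(B)$, so that $Y_k'=\alpha_{g_k}(B')$. For any invariant positive
functional $\psi$, the spectral theorem in its GNS representation gives
$$\sum_k\psi(Y_k^*Y_k)=\psi(B^*B),\qquad\sum_k\psi(Y_k'Y_k'^*)=\psi(B'B'^*).$$
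Sum (\ref{narrow}) over $k$ and let $\eta\to0$. We get $\nu_F(B^*B)\le\nu_F(B'B'^*)$.
Since $(B'^*)'=B^*$, replacing $B$ by $B'^*$ gives the opposite inequality. This is
(\ref{kms2}).
\end{pf}

It remains to verify (\ref{hyp}) at the prescribed energy, with a non-zero limit. We do
this by a maximum principle.

\begin{lmm}\label{lem:max}
For every sequence $E_n$ with $E_n/N\to\en$ there are numbers $c_n$ satisfying (\ref{hyp})
such that all the limit measures $\mu$ of Proposition \ref{pro:limit} are non-zero.
\end{lmm}
\begin{pf}
Fix $\chi\in C_c(\bfR)$ with $\chi\ge1_{[0,1]}$, and set
$$\zeta_n(y)=\Tr\bigl(\chi(H_n-y)e^{-\beta H_n}\bigr).$$
This function is continuous and has compact support. Let $y_n$ be a point where
$\zeta_n(y)e^{-\abs{y-E_n}}$ is maximal, and put $c_n=\zeta_n(y_n)$. By Lemma
\ref{lem:thermo} (ii), the value at $y=E_n'$ is at least $e^{Np-o(N)}$. By (\ref{var}),
$c_n\le e^{Np+o(N)}$. Hence
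$$\log c_n=Np+o(N),\qquad y_n-E_n=o(N).$$
Maximality also gives $\zeta_n(y_n+y)\le c_ne^{\abs y}$ for all $y$. Every non-negative
$F\in C_c(\bfR)$ is dominated by a finite sum of translates of $\chi$. So (\ref{hyp}) holds
with $y_n$ in place of $E_n$.
\par
Fix $u>0$ in $\Gamma$. Every limit measure for the centers $y_n$ is $\Gamma$-invariant and
satisfies $\mu(\chi)=1$. It follows that
$$\zeta_n(y_n\pm u)/c_n\to1 .$$
On the other hand, suppose that $\abs{y_n-E_n}\ge u$. Moving $y_n$ by $u$ towards $E_n$
increases the weight $e^{-\abs{y-E_n}}$ by the factor $e^u$. By maximality, one of the two
ratios is then at most $e^{-u}$. Consequently $\abs{y_n-E_n}<u$ for all large $n$.
\par
Thus (\ref{hyp}) holds at $E_n$ with the same $c_n$. Any $F\in C_c(\bfR)$ that dominates
$\chi(\cdot-y)$ for all $\abs y\le u$ satisfies $\mu(F)\ge1$.
\end{pf}

\noindent{\it Proof of Theorem \ref{thm:main}.}
It suffices to prove each assertion along a subsequence of an arbitrary subsequence. By
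Lemma \ref{lem:max} and Proposition \ref{pro:limit}, we may then suppose that
\begin{equation}
\frac{\Tr(F(H_n-E_n)B)}{c_ne^{\beta E_n}}\to\nu_{\tilde F}(B),\qquad
\tilde F(y)=e^{\beta y}F(y),
\label{final}
\end{equation}
for all $F\in C_c(\bfR)$ and $B\in\calA$. For $B=1$ the limit is
$\int F(y)e^{\beta y}\mu(dy)$, where $\mu$ is non-zero and $\Gamma$-invariant. Such a
measure charges every open interval of length greater than $\kappa$.
\par
(i) Choose $0\le F\le1_I$ with $\mu(F)>0$. By (\ref{final}), $\Omega_n(E_n+I)$ is at least
a positive constant times $c_ne^{\beta E_n}$. It is also at most
$Ce^{\beta E_n}\Tr e^{-\beta H_n}$. Both bounds are $e^{Ns(\en)+o(N)}$. The entropy of
$\rho_n$ on $\Lambda_n$ is $\log\Omega_n(E_n+I)$, so Lemma \ref{lem:thermo} (i) applies.
\par
(ii) Here $\mu$ is a positive multiple of the Lebesgue measure. It does not charge the end
points of an interval, so (\ref{final}) extends to indicator functions of bounded intervals.
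The limit functional is then a norm limit of the functionals $\nu_{\tilde F}$ with $F\ge0$,
and hence it satisfies the $\beta$-KMS condition. This proves (\ref{ratio}) and the statement
on $\rho_n$.
\par
(iii) The integral $\int F(y)e^{\beta y}\mu(dy)$ is positive. By invariance of $\mu$,
replacing $F$ by $F(\cdot-u)$ multiplies it by $e^{\beta u}$. The limit state is a multiple
of $\nu_{\tilde F}$, which is $\beta$-KMS. {\it End of Proof}

\section{Remarks}
We first give an example. Consider the nearest neighbor spin $1/2$ XXZ model on $\bfZ^d$,
with non-zero transverse coupling and any anisotropy. In the state with all spins up, the
correlation function of $\sigma_0^+$ and $\alpha_t(\sigma_0^-)$ is the Fourier transform of
the one-magnon spectral measure, which is absolutely continuous. It equals one at $t=0$ and
tends to zero as $t\to\infty$. So $\kappa=0$, and Theorem \ref{thm:main} (ii) applies to the
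Heisenberg ferromagnet and antiferromagnet in every dimension.
\bigskip
\par
The restriction on the width in Theorem \ref{thm:main} cannot be improved in general. For
independent spins with levels $0$ and $1$ we have $\kappa=1$, and an open shell of width one
can be empty.
\par
In the aperiodic case, no sequence of widths $\delta_n\to0$ works for all interactions. To
see this, take independent spins with levels $0,1,\theta$. This interaction is aperiodic when
$\theta$ is irrational. For each positive integer $b$, choose $n=n(b)\ge b$ with
$\delta_n<1/(2b)$. If $\abs{\theta-a/b}<1/(4bN)$ for some integer $a$, then the spectrum of
$H_n$ stays within $1/(4b)$ of $b^{-1}\bfZ$. There are then empty shells of width $\delta_n$
at every energy density. By Baire's theorem, some irrational $\theta$ has this property for
infinitely many $b$.
\bigskip
\par
When the CLT holds, the number of states can be determined up to a factor $1+o(1)$. Let
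$\kappa=0$ and $V_n=0$. Suppose that $(H_n-a_n)/\sqrt N$ converges in law, in the finite
volume Gibbs states, to a centered Gaussian of variance $\sigma^2$. Apply Theorem
\ref{thm:llt} with $\Psi=\Phi$, and approximate $e^{\beta y}1_I(y)$ by step functions. We
find that $\sigma^2>0$ and that, for $E_n-a_n=O(\sqrt N)$,
$$\Omega_n(E_n+I)=(1+o(1))\,\frac{e^{\beta E_n}\Tr e^{-\beta H_n}}{\sqrt{2\pi\sigma^2N}}\,
e^{-(E_n-a_n)^2/2\sigma^2N}\int_Ie^{\beta y}dy .$$
For the CLT under exponential decay of correlation, see \cite{BC,CBGAS}.
\bigskip
\par
Several questions remain. We do not prove the CLT itself at low temperature for $d\ge2$, so
Theorem \ref{thm:llt} is conditional there, whereas Theorems \ref{thm:char} and
\ref{thm:main} are not. The proof of Theorem \ref{thm:main} uses compactness. Unlike
\cite{BC,Tasaki,KS}, it gives no rate of convergence and does not treat observables whose
support grows with $N$. Finally, our shells contain exponentially many eigenvalues, and the
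results do not decide whether every individual eigenstate is thermal.

\begin{thebibliography}{99}
\bibitem{Bolthausen} E.Bolthausen, On the central limit theorem for stationary mixing random
fields. Ann. Probab. 10 (1982), 1047--1050.
\bibitem{BC} F.G.S.L.Brand\~ao and M.Cramer, Equivalence of statistical mechanical ensembles
for non-critical quantum systems. arXiv:1502.03263.
\bibitem{BR} O.Bratteli and D.W.Robinson, {\it Operator Algebras and Quantum Statistical
Mechanics 2}, 2nd edition. Springer, 1997.
\bibitem{CBGAS} M.Cramer, F.G.S.L.Brand\~ao, M.Gu\c{t}\u{a}, \'A.M.Alhambra and M.Scandi, A
Berry-Esseen bound for quantum lattice systems. arXiv:2605.03829.
\bibitem{DT} R.L.Dobrushin and B.Tirozzi, The central limit theorem and the problem of
equivalence of ensembles. Commun. Math. Phys. 54 (1977), 173--192.
\bibitem{GLTZ} S.Goldstein, J.L.Lebowitz, R.Tumulka and N.Zangh\`{\i}, Canonical typicality.
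Phys. Rev. Lett. 96 (2006), 050403.
\bibitem{HO} M.Horodecki and J.Oppenheim, Fundamental limitations for quantum and nanoscale
thermodynamics. Nature Commun. 4 (2013), 2059.
\bibitem{KS} T.Kuwahara and K.Saito, Eigenstate thermalization from the clustering property
of correlation. Phys. Rev. Lett. 124 (2020), 200604.
\bibitem{LR} E.H.Lieb and D.W.Robinson, The finite group velocity of quantum spin systems.
Commun. Math. Phys. 28 (1972), 251--257.
\bibitem{Lima} R.Lima, Equivalence of ensembles in quantum lattice systems: states. Commun.
Math. Phys. 24 (1972), 180--192.
\bibitem{Matsui} T.Matsui, On the algebra of fluctuation in quantum spin chains. Ann. Henri
Poincar\'e 4 (2003), 63--83. Theorem numbers refer to the arXiv version of 2002.
\bibitem{MAMW} M.P.M\"uller, E.Adlam, L.Masanes and N.Wiebe, Thermalization and canonical
typicality in translation-invariant quantum lattice systems. Commun. Math. Phys. 340 (2015),
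499--561.
\bibitem{NOS} B.Nachtergaele, Y.Ogata and R.Sims, Propagation of correlations in quantum
lattice systems. J. Stat. Phys. 124 (2006), 1--13.
\bibitem{Stone} C.Stone, On local and ratio limit theorems. Proc. Fifth Berkeley Symp. Math.
Statist. Probab., Vol. II, Part 2 (1967), 217--224.
\bibitem{Tasaki} H.Tasaki, On the local equivalence between the canonical and the
microcanonical ensembles for quantum spin systems. J. Stat. Phys. 172 (2018), 905--926.
\bibitem{Vaaler} J.D.Vaaler, Some extremal functions in Fourier analysis. Bull. Amer. Math.
Soc. 12 (1985), 183--216.
\end{thebibliography}
\end{document}
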